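\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Power-law bounds for the magnetization of the critical three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the magnetization of the Ising model on $\Z^3$ vanishes at the critical point at a polynomial rate. It is $O(h^{1/15})$ at the critical temperature in a field $h$, it is $O((\beta-\beta_c)^{1/10})$ in zero field below the critical temperature, and it is $O(\ell^{-1/15})$ at the center of a critical box of radius $\ell$ with plus boundary condition. The magnetization was known to be continuous, but to our knowledge no power-law bound was known.

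The proof uses a recursion that resembles the edge-by-edge coupling of Chen and Zhang~\cite{CZ23}, in which a single defect moves through the graph until the external field absorbs it. We charge the motion of the defect to a third cumulant instead of to the field. This gives a differential inequality for the magnetization that holds on every finite graph at every temperature.
\end{abstract}

\maketitle

\section{Introduction}

The Ising model is the basic example of a system with a phase transition. Let $G=(V,E)$ be a finite graph with $n$ vertices, let $\beta>0$ be the \emph{inverse temperature}, and let $h\ge0$ be the \emph{external field}. The Gibbs distribution on $\{-1,+1\}^V$ is
\[
  \mu_{G,\beta,h}(\sigma):=\frac{1}{Z_{G,\beta,h}}\exp\Big(\beta\sum_{\{u,v\}\in E}\sigma_u\sigma_v+h\sum_{v\in V}\sigma_v\Big),
\]
and $\av{\cdot}_{G,\beta,h}$ denotes its expectation. On the cubic lattice $\Z^3$, let $\av{\cdot}^+_{\Lambda_\ell,\beta,h}$ be the model in the box $\Lambda_\ell:=[-\ell,\ell]^3\cap\Z^3$ with all outside spins fixed to $+1$. The \emph{magnetization}, the \emph{spontaneous magnetization} and the \emph{critical point} are
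\[
  M(\beta,h):=\lim_{\ell\to\infty}\av{\sigma_0}^+_{\Lambda_\ell,\beta,h},\qquad m^*(\beta):=M(\beta,0),\qquad \beta_c:=\inf\{\beta: m^*(\beta)>0\}.
\]
A central problem is to determine how the magnetization vanishes as $(\beta,h)$ approaches $(\beta_c,0)$. In every dimension $d\ge2$ the mean-field lower bounds $M(\beta_c,h)\ge ch^{1/3}$ and $m^*(\beta_c+t)\ge ct^{1/2}$ hold for small $h,t>0$~\cite{ABF87}. Upper bounds are harder to obtain.

In the plane the exponents are known. They are $1/8$ for the spontaneous magnetization~\cite{Yang52} and $1/15$ for the critical isotherm~\cite{CGN14}. For $d\ge5$ the mean-field bounds are sharp, and for $d=4$ they are sharp up to logarithms~\cite{AF86}; the effect of a plus boundary in these dimensions is studied in~\cite{EGPS25}. The high-dimensional proofs use that the bubble diagram converges, or diverges only logarithmically, which is not the case for $d=3$.

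For nonamenable Cayley graphs, Hutchcroft~\cite{Hut23} proved that the magnetization is locally H\"older continuous. His argument uses that the spectral radius of the graph is less than one, so it does not apply to $\Z^3$.

In three dimensions, Aizenman, Duminil-Copin and Sidoravicius~\cite{ADS15} proved that $m^*(\beta_c)=0$. Their proof goes through the uniqueness of an infinite cluster and gives no rate. Conformal bootstrap computations~\cite{KPSV16} predict power laws with exponents close to $0.209$ in $h$, $0.326$ in $\beta-\beta_c$ and $0.518$ in $1/\ell$. We know of no proof of an upper bound with any positive exponent. This leaves the following question.

\begin{center}
\textit{Does the magnetization of the three-dimensional Ising model vanish at a polynomial rate?}
\end{center}

We prove that it does, for all three ways of approaching the critical state.

\begin{theorem}\label{thm:main}
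There is a constant $C$ such that the Ising model on $\Z^3$ satisfies, for all $h>0$, $t>0$ and $\ell\ge1$,
\begin{align}
  M(\beta_c,h)&\le C h^{1/15},\label{eq:main-h}\\
  m^*(\beta_c+t)&\le C t^{1/10},\label{eq:main-t}\\
  \av{\sigma_0}^+_{\Lambda_\ell,\beta_c,0}&\le C\ell^{-1/15}.\label{eq:main-l}
\end{align}
Moreover, for every $\beta\ge\beta_c$,
\begin{equation}\label{eq:main-holder}
  M(\beta,h)-m^*(\beta)\le Ch^{1/15}\qquad\text{and}\qquad m^*(\beta+t)-m^*(\beta)\le Ct^{1/11}.
\end{equation}
\end{theorem}

\begin{remark}
In terms of critical exponents, \eqref{eq:main-h} and~\cite{ABF87} give $3\le\delta\le15$. The left side of~\eqref{eq:main-l} is the probability that the origin is connected to the boundary in the critical wired FK-Ising model, so this one-arm probability decays polynomially. The proof does not use~\cite{ADS15}, and thus it also gives a new proof that $m^*(\beta_c)=0$.
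\end{remark}

Table~\ref{tab:comparison} places Theorem~\ref{thm:main} among the earlier results.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
results & graph & $M(\beta_c,h)$ & $m^*(\beta_c+t)$\\
\hline
\cite{Yang52,CGN14} & $\Z^2$ & $\Theta(h^{1/15})$ & $\Theta(t^{1/8})$\\
\hline
\cite{AF86} & $\Z^d$, $d\ge4$ & $h^{1/3+o(1)}$ & $t^{1/2+o(1)}$\\
\hline
\cite{Hut23} & nonamenable Cayley & $h^{\Omega(1)}$ & $t^{\Omega(1)}$\\
\hline
\cite{ADS15} & $\Z^3$ & $o(1)$ & $o(1)$\\
\hline
Theorem~\ref{thm:main} & $\Z^3$ & $O(h^{1/15})$ & $O(t^{1/10})$\\
\hline
\end{tabular}
\medskip
\caption{Bounds on the magnetization near the critical point}
\label{tab:comparison}
\end{table}

We derive Theorem~\ref{thm:main} from a statement about arbitrary finite graphs. Define the magnetization and the energy per vertex by
\[
  M_G(\beta,h):=\frac1n\sum_{v\in V}\av{\sigma_v}_{G,\beta,h},\qquad U_G(\beta,h):=\frac1n\sum_{\{u,v\}\in E}\av{\sigma_u\sigma_v}_{G,\beta,h}.
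\]
Let $\phi_{G,\beta,h}$ be the associated random cluster distribution on $2^E$ (see Section~\ref{sec:rooted}). The next theorem says that a small field changes few edges of it, whatever the temperature and the degrees.

\begin{theorem}\label{thm:coupling}
Let $G$ be a finite graph with $n$ vertices, let $\beta,h>0$, and let $p=1-e^{-2\beta}$. Then
\begin{equation}\label{eq:energy}
  0\le U_G(\beta,h)-U_G(\beta,0)\le\frac4p\,M_G(\beta,h)\,h^{1/3}.
\end{equation}
Consequently there is a coupling of $X\sim\phi_{G,\beta,0}$ and $Y\sim\phi_{G,\beta,h}$ such that $X\subseteq Y$ and
\[
  \E|Y\setminus X|\le 2n\,M_G(\beta,h)\,h^{1/3}.
\]
\end{theorem}

The proof reveals edges in an order that preserves the form of a defect, as does the coupling that Chen and Zhang~\cite{CZ23} designed for their near-linear time Ising sampler. They compare two instances of the subgraph-world model that differ by a defect at one vertex, and they reveal edges one at a time. After each step the two remaining instances again differ by a vertex defect, which has either stayed in place or crossed the revealed edge. At every new vertex the field absorbs the defect with probability of order $\tanh h$. This bounds the expected number of disagreements by $O(\tanh^{-2}h)$ on every graph.

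That bound is too weak as $h\to0$, which is the limit we need. Our recursion reveals the edges at a root vertex and works with averages. Our defect is a linear function of the spins, and revealing an edge either absorbs its weight at one endpoint or adds weight there. The new observation is that the third cumulant of the defect is a potential for this process. At every step it decreases in expectation by enough to pay for the cube of the amount transported, and it is zero at the end by spin-flip symmetry (Lemmas~\ref{lem:two-identities} and~\ref{lem:transport}). The same recursion shows that the covariance matrix of the spins decreases with $h$ in the positive semidefinite order. Together with the infrared bound~\cite{FSS76}, this lifts~\eqref{eq:energy} from the energy to the magnetization.

Several parts of this strategy have precedents. Lebowitz~\cite{Leb77} showed that agreement of energies forces agreement of all even correlations, and~\cite{ADS15} combines a comparison of two states with the infrared bound. Hutchcroft~\cite{Hut23} also obtains power laws from a H\"older estimate in a graphical representation. Passing from the $h$-direction to the $\beta$-direction with a differential inequality follows~\cite{ABF87}. Tracking cumulants under successive conditioning is in the spirit of localization schemes and trickle-down arguments~\cite{CE22,AKV24}. Covariances with the number of open edges were recently bounded at zero field, by a different method, in~\cite{FGZ26}. Our proofs rely only on the classical facts listed in Section~\ref{sec:prelim}.

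\subsection{Open problems}
The exponents in Theorem~\ref{thm:main} are not expected to be sharp, and we leave two questions.
\begin{itemize}
\item Prove that $\delta\le5$. With the predicted exponents, the two sides of~\eqref{eq:energy} at $\beta_c$ are about $h^{0.57}$ and $h^{0.54}$. So most of our loss should lie in the passage from energy to magnetization in Lemma~\ref{lem:sum-rule}.
\item Find a proof that avoids reflection positivity. Theorem~\ref{thm:coupling} holds on every graph, but the infrared bound is not available for general finite-range interactions on $\Z^3$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For random variables $A,B,Q$ on a finite probability space, the \emph{third cumulant} is
\[
  \kappa(A,B,Q):=\E\big[(A-\E A)(B-\E B)(Q-\E Q)\big].
\]
It is symmetric and trilinear. A subscript on $\E$, $\Cov$, $\Var$ or $\kappa$ indicates the distribution. For a spin configuration $\sigma$ we write $z_v:=\one[\sigma_v=-1]$, so that $\sigma_v=1-2z_v$. Throughout, $p=p(\beta):=1-e^{-2\beta}$.

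\subsection{Correlation inequalities and the infrared bound}

\subsubsection{Finite graphs}
The following inequalities allow a separate coupling $J_e\ge0$ on each edge and a separate field $h_v\in[0,\infty]$ at each vertex. The value $h_v=\infty$ means that $\sigma_v$ is pinned to $+1$.

\begin{proposition}[{Griffiths, see~\cite[Chapter 3]{FV17}; GHS~\cite{GHS70}}]\label{prop:corr}
In such a ferromagnetic Ising model on a finite graph:
\begin{enumerate}
\item for every vertex set $S$, the expectation of $\prod_{v\in S}\sigma_v$ is nonnegative, and it is nondecreasing in every coupling and every field;
\item for all $u,v$, the covariance $\Cov(\sigma_u,\sigma_v)$ is nonnegative, and it is nonincreasing in every field.
\end{enumerate}
\end{proposition}

\subsubsection{The torus and the infinite lattice}
For even $L\ge4$, let $\T_L$ be the nearest-neighbor graph on $(\Z/L\Z)^3$. Let $\T_L^*:=\frac{2\pi}{L}\Z^3\cap(-\pi,\pi]^3$ and $D(k):=\sum_{j=1}^3(1-\cos k_j)$.

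\begin{proposition}[{infrared bound~\cite{FSS76}, see~\cite[Chapter 10]{FV17}}]\label{prop:IR}
For every $\beta>0$ and every $k\in\T_L^*\setminus\{0\}$,
\[
  \sum_{x\in\T_L}\av{\sigma_0\sigma_x}_{\T_L,\beta,0}\cos(k\cdot x)\le\frac{1}{2\beta D(k)}.
\]
\end{proposition}

\begin{proposition}[{see~\cite[Chapter 3]{FV17}}]\label{prop:limit}
We have $0<\beta_c<\infty$, and $M(\beta,h)$ is nondecreasing in both arguments. For $h>0$ the infinite-volume Gibbs state is unique, so $M_{\T_L}(\beta,h)\to M(\beta,h)$ as $L\to\infty$.
\end{proposition}

We also need a standard consequence of Proposition~\ref{prop:corr}, which is proved in Appendix~\ref{app:lro}.

\begin{proposition}\label{prop:lro}
Let $R_L(\beta):=L^{-3}\sum_{x\in\T_L}\av{\sigma_0\sigma_x}_{\T_L,\beta,0}$. Then $\limsup_{L\to\infty}R_L(\beta)\le m^*(\beta)^2$.
\end{proposition}

\subsection{Rooted systems and the random cluster model}\label{sec:rooted}
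The \emph{random cluster distribution} with field $h\ge0$ is
\[
  \phi_{G,\beta,h}(S)\propto p^{|S|}(1-p)^{|E\setminus S|}\prod_{\text{components $\mathcal C$ of }(V,S)}\big(1+e^{-2h|\mathcal C|}\big),\qquad S\subseteq E.
\]
We work with the joint distribution of spins and edges of Edwards and Sokal~\cite{ES88}, in a form that is closed under revealing edges.

\begin{definition}
A \emph{rooted system} $H$ is a finite multigraph, with loops allowed, on a vertex set $W\cup\{g\}$, together with a weight $x_e>0$ for each edge $e$. The vertex $g\notin W$ is the \emph{root}. The distribution $\P_H$ on pairs $(\sigma,\omega)$, where $\sigma\in\{-1,+1\}^W$ and $\omega$ is a set of edges, is
\[
  \P_H(\sigma,\omega)\propto\prod_{e=\{u,v\}\in\omega}x_e\one[\sigma_u=\sigma_v],\qquad\text{with the convention }\sigma_g=+1.
\]
Edges in $\omega$ are \emph{open} and the others are \emph{closed}.
\end{definition}

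Summing over $\omega$ gives $\sigma$ the weight $\prod_{e=\{u,v\}}(1+x_e\one[\sigma_u=\sigma_v])$. So the spin marginal is a ferromagnetic Ising model on $W$ in which the edges at $g$ act as nonnegative fields, and Proposition~\ref{prop:corr} applies to it.

Given $G$ and $\beta,h>0$, let $H(G,\beta,h)$ be the rooted system with $W=V$ in which every edge of $G$ has weight $e^{2\beta}-1$, and every vertex is joined to $g$ by an edge of weight $e^{2h}-1$. For $h=0$ we omit the edges at $g$. The following standard relations are checked in Appendix~\ref{app:ES}.

\begin{proposition}\label{prop:ES}
Let $(\sigma,\omega)\sim\P_H$ with $H=H(G,\beta,h)$. Then:
\begin{enumerate}
\item $\sigma\sim\mu_{G,\beta,h}$ and $\omega\cap E\sim\phi_{G,\beta,h}$;
\item $\E_H|\omega\cap E|=\frac p2\big(|E|+nU_G(\beta,h)\big)$;
\item $\Cov_H(|\omega\cap E|,A)=\frac p2\,\partial_\beta\av{A}_{G,\beta,h}$ for every function $A$ of $\sigma$;
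\item $\phi_{G,\beta,h}$ stochastically dominates $\phi_{G,\beta,0}$.
\end{enumerate}
\end{proposition}

\section{Proof outline}\label{sec:outline}

This section proves both theorems from four lemmas. Section~\ref{sec:diff} treats arbitrary graphs, and Section~\ref{sec:Z3} treats the cubic lattice.

\subsection{A differential inequality}\label{sec:diff}
The recursion of Section~\ref{sec:defect} yields the next two lemmas. In both, $G$ is any finite graph and $\beta>0$.

\begin{lemma}\label{lem:loewner}
For every $a\in\R^V$, the variance of $\sum_va_v\sigma_v$ under $\mu_{G,\beta,h}$ is nonincreasing in $h\in[0,\infty)$.
\end{lemma}

For $a\ge0$ this follows from the GHS inequality, but we need it for vectors with both signs. The case $a\equiv1$ says that $M_G(\beta,\cdot)$ is concave on $[0,\infty)$. Note also that $M_G(\beta,0)=0$.

\begin{lemma}\label{lem:diff}
For every $h>0$,
\[
  \frac{\partial M_G}{\partial\beta}\le\frac2p\,M_G^{2/3}\Big(-\frac{\partial^2M_G}{\partial h^2}\Big)^{1/3}.
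\]
\end{lemma}

\begin{remark}
The powers in Lemma~\ref{lem:diff} match mean-field scaling. If $M\asymp h^{1/3}$, $\partial_\beta M\asymp h^{-1/3}$ and $-\partial_h^2M\asymp h^{-5/3}$, then both sides have order $h^{-1/3}$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Fix $\beta$, write $f(s):=M_G(\beta,s)$, and let $\Delta:=U_G(\beta,h)-U_G(\beta,0)$. Proposition~\ref{prop:corr} gives $\Delta\ge0$. Both $\partial_hU_G$ and $\partial_\beta M_G$ equal $n^{-1}\partial_\beta\partial_h\log Z_{G,\beta,h}$. Since $f$ is nondecreasing, Lemma~\ref{lem:diff} gives
\[
  \Delta=\int_0^h\partial_\beta M_G(\beta,s)\,ds\le\frac2p\,f(h)^{2/3}\int_0^h(-f''(s))^{1/3}\,ds.
\]
Integration by parts gives $\int_0^h-sf''(s)\,ds=f(h)-hf'(h)\le f(h)$. By H\"older's inequality,
\[
  \int_0^h(-f''(s))^{1/3}\,ds\le\Big(\int_0^h-sf''(s)\,ds\Big)^{1/3}\Big(\int_0^hs^{-1/2}\,ds\Big)^{2/3}\le f(h)^{1/3}(4h)^{1/3}.
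\]
As $4^{1/3}\le2$, this proves~\eqref{eq:energy}. By Proposition~\ref{prop:ES}(4) there is a coupling with $X\subseteq Y$. By Proposition~\ref{prop:ES}(2), any such coupling has $\E|Y\setminus X|=\E|Y|-\E|X|=pn\Delta/2$.
\end{proof}

Inequality~\eqref{eq:energy} also lets us compare two temperatures on $\Z^3$.

\begin{proposition}\label{prop:compare}
Let $\beta,t,h>0$ and $p=p(\beta)$. Then
\begin{align}
  M(\beta+t,h)&\le2\exp\big(8t\,h^{-2/3}/p\big)\,M(\beta,h),\label{eq:compare-mult}\\
  m^*(\beta+t)&\le M(\beta,h)+4t\,h^{-2/3}/p.\label{eq:compare-add}
\end{align}
\end{proposition}

\begin{proof}
Let $G=\T_L$ and $I(b):=h^{-1}\int_0^hM_G(b,s)\,ds$. By concavity and monotonicity in $s$,
\[
  \tfrac12M_G(b,h)\le I(b)\le M_G(b,h).
\]
For $b\ge\beta$ we have $p(b)\ge p$, so~\eqref{eq:energy} gives
\[
  I'(b)=\frac{U_G(b,h)-U_G(b,0)}{h}\le\frac4p\,h^{-2/3}M_G(b,h)\le\frac4p\,h^{-2/3}\min\{2I(b),1\}.
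\]
Integrating over $[\beta,\beta+t]$ yields $I(\beta+t)\le\exp(8th^{-2/3}/p)I(\beta)$ and $I(\beta+t)\le I(\beta)+4th^{-2/3}/p$. Now let $L\to\infty$ and use Proposition~\ref{prop:limit}. The first inequality gives~\eqref{eq:compare-mult}. By bounded convergence, $I(\beta+t)$ tends to $h^{-1}\int_0^hM(\beta+t,s)\,ds\ge m^*(\beta+t)$, so the second gives~\eqref{eq:compare-add}.
\end{proof}

\subsection{From the energy to the magnetization}\label{sec:Z3}
The remaining two lemmas are proved in Section~\ref{sec:lift}. The first shows that the field cannot create much magnetization without changing the energy.

\begin{lemma}\label{lem:sum-rule}
For even $L\ge4$ and $\beta,h>0$,
\[
  M_{\T_L}(\beta,h)^2\le R_L(\beta)+\Big(5+\frac1\beta\Big)\big(U_{\T_L}(\beta,h)-U_{\T_L}(\beta,0)\big)^{1/3}.
\]
\end{lemma}

The second replaces a plus boundary by a field.

\begin{lemma}\label{lem:boundary}
For all $\beta>0$ and integers $\ell\ge1$, we have $\av{\sigma_0}^+_{\Lambda_\ell,\beta,0}\le4M(\beta,1/\ell)$.
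\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\beta_0:=\beta_c/2$, $p_0:=p(\beta_0)$ and $C_0:=(5+1/\beta_0)(4/p_0)^{1/3}$. Let $\beta\ge\beta_0$ and $h>0$, and abbreviate $M=M(\beta,h)$ and $m^*=m^*(\beta)$. We insert~\eqref{eq:energy} into Lemma~\ref{lem:sum-rule} and let $L\to\infty$. By Propositions~\ref{prop:limit} and~\ref{prop:lro},
\[
  M^2-(m^*)^2\le C_0\,M^{1/3}h^{1/9}.
\]
Let $u:=M-m^*$, so that $0\le u\le M$, and note that $M\ge\tanh h>0$ by Proposition~\ref{prop:corr}. Since $uM\le M^2-(m^*)^2$, we get $u^{5/3}\le uM^{2/3}\le C_0h^{1/9}$. With $C_1:=C_0^{3/5}$, this reads
\begin{equation}\label{eq:isotherm}
  M(\beta,h)-m^*(\beta)\le C_1h^{1/15}\qquad\text{for all }\beta\ge\beta_0,\ h>0.
\end{equation}
This is the first half of~\eqref{eq:main-holder}.

For $\beta_0\le\beta<\beta_c$ we have $m^*(\beta)=0$. Then~\eqref{eq:compare-mult} and~\eqref{eq:isotherm} give
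\[
  M(\beta_c,h)\le2\exp\big(8(\beta_c-\beta)h^{-2/3}/p_0\big)\,C_1h^{1/15}.
\]
Letting $\beta\uparrow\beta_c$ gives $M(\beta_c,h)\le2C_1h^{1/15}$, which is~\eqref{eq:main-h}. By Lemma~\ref{lem:boundary}, \eqref{eq:main-l} follows.

Next we apply~\eqref{eq:compare-mult} at $\beta_c$ with $h=t^{3/2}$:
\[
  m^*(\beta_c+t)\le M(\beta_c+t,t^{3/2})\le2e^{8/p_0}M(\beta_c,t^{3/2})\le4e^{8/p_0}C_1\,t^{1/10}.
\]
This is~\eqref{eq:main-t}. Finally, for $\beta\ge\beta_c$, \eqref{eq:compare-add} and~\eqref{eq:isotherm} with $h=t^{15/11}$ give
\[
  m^*(\beta+t)-m^*(\beta)\le C_1h^{1/15}+4th^{-2/3}/p_0=(C_1+4/p_0)\,t^{1/11}.\qedhere
\]
\end{proof}

\section{Transporting a defect}\label{sec:defect}

We now prove Lemmas~\ref{lem:loewner} and~\ref{lem:diff}. Both follow from statements about arbitrary rooted systems, which we prove by induction on the number of edges.

A \emph{linear statistic} of a rooted system is a function $A=\sum_{v\in W}a_vz_v$ with real coefficients. It is \emph{nonnegative} if all $a_v\ge0$. Linear statistics play the role of the vertex defects of~\cite{CZ23}. We also define
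\[
  N(H):=\sum_{v\in W}\E_H[\sigma_v],
\]
which is nonnegative by Proposition~\ref{prop:corr}.

\begin{lemma}\label{lem:positivity}
Let $H$ be a rooted system, $A$ a linear statistic and $Q$ a nonnegative linear statistic. Then $\kappa_H(A,A,Q)\ge0$.
\end{lemma}

\begin{lemma}\label{lem:transport}
Let $H$ be a rooted system, $F$ a subset of its edges and $A$ a nonnegative linear statistic. Then
\[
  -\Cov_H(|\omega\cap F|,A)\le\kappa_H(A,A,A)^{1/3}\,N(H)^{2/3}.
\]
\end{lemma}

\begin{proof}[Proof of Lemmas~\ref{lem:loewner} and~\ref{lem:diff}]
Let $h>0$, $H=H(G,\beta,h)$ and $K:=\sum_{v\in V}z_v$. Differentiating a covariance in $h$ gives the third cumulant with $\sum_v\sigma_v=n-2K$. So for $A=\sum_va_vz_v$,
\begin{equation}\label{eq:derivative}
  \partial_h\Var_H\Big(\sum_va_v\sigma_v\Big)=-8\,\kappa_H(A,A,K).
\end{equation}
This is nonpositive by Lemma~\ref{lem:positivity}. The variance is continuous at $h=0$, so Lemma~\ref{lem:loewner} follows.

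Since $n\,\partial_hM_G=\Var_H(\sum_v\sigma_v)$, the case $a\equiv1$ of~\eqref{eq:derivative} gives $\kappa_H(K,K,K)=-\frac n8\partial_h^2M_G$. We also have $N(H)=nM_G$ and $\E_HK=\frac n2(1-M_G)$. By Proposition~\ref{prop:ES}(3) and Lemma~\ref{lem:transport} with $F=E$ and $A=K$,
\[
  \frac{pn}{4}\,\partial_\beta M_G=-\Cov_H(|\omega\cap E|,K)\le\Big(-\frac n8\,\partial_h^2M_G\Big)^{1/3}(nM_G)^{2/3}.
\]
Dividing by $pn/4$ gives Lemma~\ref{lem:diff}.
\end{proof}

\subsection{Revealing one edge}\label{sec:reveal}
Call a rooted system \emph{terminal} if no edge joins $g$ to $W$. In particular, a system without edges is terminal.

\begin{fact}\label{fact:terminal}
If $H$ is terminal, then $N(H)=0$, every third cumulant of linear statistics is zero, and every linear statistic is uncorrelated with every function of $\omega$.
\end{fact}

\begin{proof}
The map $(\sigma,\omega)\mapsto(-\sigma,\omega)$ preserves $\P_H$. It negates each $\sigma_v$ and each centered linear statistic.
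\end{proof}

Now suppose that $H$ is not terminal, and fix an edge $e=\{g,y\}$ with $y\in W$. Let $H_0$ be obtained from $H$ by deleting $e$. Let $H_1$ be obtained by contracting $e$, so that $y$ is merged into the root. Both have one edge fewer than $H$. We write $\P_i,\E_i,\Cov_i,\kappa_i$ for the quantities of $H_i$. We regard both $\P_0$ and $\P_1$ as distributions of $(\sigma,\omega\setminus\{e\})$, with $\sigma_y=+1$ under $\P_1$. A linear statistic of $H$ is then a linear statistic of $H_0$ and, after dropping its $y$-term, of $H_1$.

Set
\[
  z:=z_y,\qquad w:=\P_H(e\in\omega),\qquad\alpha:=\P_0(z=0),\qquad\rho:=1-\alpha.
\]
Proposition~\ref{prop:corr} gives $\alpha\ge1/2$. By the definition of $\P_H$, the pair $(\sigma,\omega\setminus\{e\})$ has law $\P_0$ given that $e$ is closed, and law $\P_1$ given that $e$ is open. Moreover,
\[
  \P_1=\P_0(\,\cdot\mid z=0).
\]
Hence every function $A$ of $(\sigma,\omega\setminus\{e\})$ satisfies
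\begin{equation}\label{eq:shift}
  d_A:=\E_0A-\E_1A=\frac{\Cov_0(A,z)}{\alpha}.
\end{equation}
If $A$ is a nonnegative linear statistic, then $d_A\ge0$ by Proposition~\ref{prop:corr}.

\begin{proposition}\label{prop:mixture}
For all functions $A,B,Q$ of $\sigma$,
\begin{multline*}
  \kappa_H(A,B,Q)=(1-w)\kappa_0(A,B,Q)+w\kappa_1(A,B,Q)\\
  +w(1-w)\Big[\frac{d_A\kappa_0(B,Q,z)+d_B\kappa_0(A,Q,z)+d_Q\kappa_0(A,B,z)}{\alpha}+(2+2w)\,d_Ad_Bd_Q\Big].
\end{multline*}
\end{proposition}

\begin{proof}
Since $\E_HA=(1-w)\E_0A+w\E_1A$, we can write
\[
  A-\E_HA=(A-\E_0A)+wd_A=(A-\E_1A)-(1-w)d_A,
\]
and likewise for $B$ and $Q$. We expand the triple product using the first form under $\P_0$ and the second under $\P_1$. With $\Theta:=\Cov_0-\Cov_1$, this gives
\begin{multline*}
  \kappa_H(A,B,Q)=(1-w)\kappa_0(A,B,Q)+w\kappa_1(A,B,Q)\\
  +w(1-w)\big[d_A\Theta(B,Q)+d_B\Theta(A,Q)+d_Q\Theta(A,B)+(2w-1)\,d_Ad_Bd_Q\big].
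\end{multline*}
Now apply~\eqref{eq:shift} to the function $(B-\E_0B)(Q-\E_0Q)$. Its $\P_0$-mean is $\Cov_0(B,Q)$, its $\P_1$-mean is $\Cov_1(B,Q)+d_Bd_Q$, and its $\P_0$-covariance with $z$ is $\kappa_0(B,Q,z)$. Therefore
\[
  \Theta(B,Q)=\frac{\kappa_0(B,Q,z)}{\alpha}+d_Bd_Q.
\]
Substituting this for the three terms containing $\Theta$ proves the claim.
\end{proof}

We can now describe how a defect $A$ evolves. If $e$ is open, the weight of $A$ at $y$ is absorbed by the root, because $z=0$. If $e$ is closed, we replace $A$ by
\[
  A':=A+\frac{wd_A}{\alpha}\,z,
\]
which has extra weight at $y$. If $A$ is a nonnegative linear statistic, then so is $A'$. The coefficient is chosen to cancel a term of Proposition~\ref{prop:mixture}. We will see in~\eqref{eq:cov-step} that the same choice also closes the recursion for covariances.

\begin{lemma}\label{lem:two-identities}
For all linear statistics $A$ and $Q$,
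\begin{equation}\label{eq:quadratic}
\begin{split}
  \kappa_H(A,A,Q)={}&(1-w)\kappa_0(A',A',Q)+w\kappa_1(A,A,Q)\\
  &+w(1-w)\,d_Q\Big[\frac{\kappa_0(A,A,z)}{\alpha}+\Big(2+\frac w\alpha\Big)d_A^2\Big].
\end{split}
\end{equation}
If $A$ is nonnegative, then also
\begin{equation}\label{eq:cubic}
  \kappa_H(A,A,A)\ge(1-w)\kappa_0(A',A',A')+w\kappa_1(A,A,A)+w(1-w)\,d_A^3.
\end{equation}
\end{lemma}

\begin{proof}
Let $s:=\rho/\alpha\in[0,1]$ and $c:=wd_A/\alpha$. Since $z$ is $\{0,1\}$-valued, $(z-\rho)^2=(\alpha-\rho)(z-\rho)+\alpha\rho$. Hence every function $B$ of $\sigma$ satisfies
\begin{equation}\label{eq:boolean}
  \kappa_0(B,z,z)=(\alpha-\rho)\Cov_0(B,z)=\alpha^2(1-s)\,d_B.
\end{equation}
By trilinearity and~\eqref{eq:boolean},
\[
  \kappa_0(A',A',Q)=\kappa_0(A,A,Q)+2c\,\kappa_0(A,Q,z)+w^2(1-s)\,d_A^2d_Q.
\]
Multiply this by $1-w$ and subtract it from Proposition~\ref{prop:mixture} with $B=A$. The terms containing $\kappa_0(A,Q,z)$ cancel. The coefficient of $w(1-w)d_A^2d_Q$ becomes
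\[
  2+2w-w(1-s)=2+w(1+s)=2+w/\alpha.
\]
This proves~\eqref{eq:quadratic}.

For~\eqref{eq:cubic}, note that $d_z=\rho$. So~\eqref{eq:boolean} gives
\begin{align*}
  \kappa_0(A',A',A')&=\kappa_0(A,A,A)+3c\,\kappa_0(A,A,z)+3c^2\alpha^2(1-s)\,d_A+c^3\alpha^2(1-s)\rho\\
  &=\kappa_0(A,A,A)+3c\,\kappa_0(A,A,z)+w^2(1-s)(3+ws)\,d_A^3.
\end{align*}
Multiply this by $1-w$ and subtract it from Proposition~\ref{prop:mixture} with $B=Q=A$. The terms containing $\kappa_0(A,A,z)$ cancel. The coefficient of $w(1-w)d_A^3$ becomes
\[
  2+2w-w(1-s)(3+ws)=2-w+ws\big(3-w(1-s)\big)\ge1.
\]
Since $d_A\ge0$, this proves~\eqref{eq:cubic}.
\end{proof}

\subsection{Positivity of the third cumulant (proof of Lemma~\ref{lem:positivity})}
We use induction on the number of edges, for all $A$ and $Q$ at once. If $H$ is terminal, the claim follows from Fact~\ref{fact:terminal}. Otherwise we reveal an edge as in Section~\ref{sec:reveal} and use~\eqref{eq:quadratic}.

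Both $Q$ and $z$ are nonnegative linear statistics. So the three cumulants $\kappa_0(A',A',Q)$, $\kappa_1(A,A,Q)$ and $\kappa_0(A,A,z)$ are nonnegative by the induction hypothesis. As $d_Q\ge0$, every term on the right of~\eqref{eq:quadratic} is nonnegative. \qed

\subsection{The cost of transport (proof of Lemma~\ref{lem:transport})}
We again use induction on the number of edges, for all $F$ and $A$ at once. If $H$ is terminal, both sides vanish by Fact~\ref{fact:terminal}. Otherwise we reveal an edge $e=\{g,y\}$ as in Section~\ref{sec:reveal}.

Let $B:=|\omega\cap(F\setminus\{e\})|$. Then $|\omega\cap F|$ equals $B$ when $e$ is closed, and $B+\one[e\in F]$ when $e$ is open. The law of total covariance gives
\[
  \Cov_H(|\omega\cap F|,A)=(1-w)\Cov_0(B,A)+w\Cov_1(B,A)+w(1-w)\big(d_B-\one[e\in F]\big)d_A.
\]
By~\eqref{eq:shift}, $wd_Ad_B=\Cov_0(B,A'-A)$. Therefore
\begin{equation}\label{eq:cov-step}
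  -\Cov_H(|\omega\cap F|,A)=-(1-w)\Cov_0(B,A')-w\Cov_1(B,A)+w(1-w)\one[e\in F]\,d_A.
\end{equation}
The first two terms are smaller instances of the same problem. The last term is the amount transported across $e$.

Write
\[
  k_0:=\kappa_0(A',A',A'),\qquad k_1:=\kappa_1(A,A,A),\qquad N_i:=N(H_i).
\]
These numbers are nonnegative by Lemma~\ref{lem:positivity} and Proposition~\ref{prop:corr}, and so is $d_A$. Since $\sigma_y=+1$ under $\P_1$,
\begin{equation}\label{eq:N-step}
  N(H)=(1-w)N_0+w(N_1+1)\ge(1-w)N_0+wN_1+w(1-w).
\end{equation}
We apply the induction hypothesis to $(H_0,A')$ and to $(H_1,A)$ in~\eqref{eq:cov-step}. Then we use H\"older's inequality with exponents $3$ and $3/2$, and with weights $1-w$, $w$ and $w(1-w)$:
\begin{align*}
  -\Cov_H(|\omega\cap F|,A)
  &\le(1-w)\,k_0^{1/3}N_0^{2/3}+w\,k_1^{1/3}N_1^{2/3}+w(1-w)\,d_A\\
  &\le\big[(1-w)k_0+wk_1+w(1-w)d_A^3\big]^{1/3}\big[(1-w)N_0+wN_1+w(1-w)\big]^{2/3}\\
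  &\le\kappa_H(A,A,A)^{1/3}\,N(H)^{2/3}.
\end{align*}
The last step uses~\eqref{eq:cubic} and~\eqref{eq:N-step}. \qed

\section{Lifting the estimate to the magnetization}\label{sec:lift}

In this section $G=\T_L$ and $n=L^3$. We fix $\beta$ and write $\av{\cdot}_h$ and $\Cov_h$ for the expectation and covariance under $\mu_{\T_L,\beta,h}$. By translation invariance, $\av{\sigma_x}_h=M_{\T_L}(\beta,h)$ for every $x$.

\subsection{A sum rule (proof of Lemma~\ref{lem:sum-rule})}
Let $m:=M_{\T_L}(\beta,h)$ and $\Delta:=U_{\T_L}(\beta,h)-U_{\T_L}(\beta,0)\ge0$. Consider the covariance that the field removes, and its Fourier transform:
\[
  \Gamma(x):=\av{\sigma_0\sigma_x}_0-\Cov_h(\sigma_0,\sigma_x),\qquad\widehat\Gamma(k):=\sum_{x\in\T_L}\Gamma(x)\cos(k\cdot x).
\]
Since $\av{\sigma_x}_0=0$, the matrix $(\Gamma(x-x'))_{x,x'}$ is the covariance matrix of the spins at field $0$ minus the covariance matrix at field $h$. It is positive semidefinite by Lemma~\ref{lem:loewner}, and it is at most the covariance matrix at field $0$. Both matrices are symmetric and translation invariant, so their eigenvalues are their Fourier coefficients. With Proposition~\ref{prop:IR} we obtain
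\begin{equation}\label{eq:modes}
  0\le\widehat\Gamma(0)\le nR_L(\beta),\qquad0\le\widehat\Gamma(k)\le\frac{1}{2\beta D(k)}\quad\text{for }k\in\T_L^*\setminus\{0\}.
\end{equation}

Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the unit vectors. We have $\Gamma(0)=m^2$ and $\Gamma(0)-\Gamma(\mathbf e_j)=\av{\sigma_0\sigma_{\mathbf e_j}}_h-\av{\sigma_0\sigma_{\mathbf e_j}}_0$. Summing the latter over $j$ gives $\Delta$. By Fourier inversion,
\begin{equation}\label{eq:sum-rules}
  \frac1n\sum_{k\in\T_L^*}\widehat\Gamma(k)=m^2\qquad\text{and}\qquad\frac1n\sum_{k\in\T_L^*}D(k)\widehat\Gamma(k)=\Delta.
\end{equation}
So the total spectral mass is $m^2$. The infrared bound limits the mass at low frequencies, and $\Delta$ limits the mass at high frequencies.

Fix $P>0$. We use that $D(k)\ge2\|k\|_\infty^2/\pi^2$ on $(-\pi,\pi]^3$. For an integer $r\ge1$, at most $24r^2+2\le26r^2$ points of $\T_L^*$ have $\|k\|_\infty=2\pi r/L$, and each of them has $D(k)\ge8r^2/L^2$. So~\eqref{eq:modes} gives
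\[
  \frac1n\sum_{0<\|k\|_\infty\le P}\widehat\Gamma(k)\le\frac1{L^3}\sum_{1\le r\le PL/(2\pi)}26r^2\cdot\frac{L^2}{16\beta r^2}\le\frac P\beta.
\]
All terms of the second sum in~\eqref{eq:sum-rules} are nonnegative by~\eqref{eq:modes}. Hence
\[
  \frac1n\sum_{\|k\|_\infty>P}\widehat\Gamma(k)\le\frac{\pi^2}{2P^2}\,\Delta\le\frac{5\Delta}{P^2}.
\]
Adding the term $k=0$, we get $m^2\le R_L(\beta)+P/\beta+5\Delta/P^2$. The lemma follows by taking $P=\Delta^{1/3}$, or by letting $P\to0$ if $\Delta=0$. \qed

\subsection{Plus boundary conditions (proof of Lemma~\ref{lem:boundary})}
Let $h=1/\ell$, let $L\ge4\ell$ be a multiple of $2\ell$, and let $m:=M_{\T_L}(\beta,h)$. Let $\mathcal B$ be the set of vertices of $\T_L$ with at least one coordinate divisible by $\ell$, so that $|\mathcal B|\le3n/\ell$. Put $S:=\sum_x\sigma_x$.

We pin the vertices of $\mathcal B$ to $+1$ one at a time. Let $\nu$ be the distribution just before $b\in\mathcal B$ is pinned. Pinning $b$ increases the mean of $S$ by
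\[
  \frac{\Cov_\nu(S,\sigma_b)}{1+\E_\nu\sigma_b}\le\Cov_\nu(S,\sigma_b)\le\Cov_h(S,\sigma_b)=\partial_hM_{\T_L}(\beta,h)\le\frac mh.
\]
The first two inequalities use Proposition~\ref{prop:corr}. The equality uses translation invariance, and the last inequality uses concavity in $h$. Therefore
\begin{equation}\label{eq:pinned}
  \frac1n\av{S\mid\sigma_{\mathcal B}\equiv+1}_h\le m+\frac{|\mathcal B|}{n}\cdot\frac mh\le4m.
\end{equation}

The set $\mathcal B$ cuts the torus into cubes of side $\ell-1$. Given $\sigma_{\mathcal B}\equiv+1$, each cube carries an Ising model with plus boundary condition. The cube containing a vertex $x\notin\mathcal B$ lies inside $x+\Lambda_\ell$. So Proposition~\ref{prop:corr} gives
\[
  \av{\sigma_x\mid\sigma_{\mathcal B}\equiv+1}_h\ge\av{\sigma_0}^+_{\Lambda_\ell,\beta,0}.
\]
The same bound is trivial for $x\in\mathcal B$. Averaging over $x$ and using~\eqref{eq:pinned} gives $\av{\sigma_0}^+_{\Lambda_\ell,\beta,0}\le4M_{\T_L}(\beta,1/\ell)$. The lemma follows from Proposition~\ref{prop:limit} as $L\to\infty$. \qed

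\appendix

\section{Missing proofs}

\subsection{Proof of Proposition~\ref{prop:lro}}\label{app:lro}
Fix $\ell\ge1$ and let $L$ be large. Suppose that $x\in\T_L$ is at $\ell^\infty$-distance more than $2\ell+1$ from $0$. Then the boxes $\Lambda_\ell$ and $x+\Lambda_\ell$ are disjoint and no edge joins them. Pinning all spins outside the two boxes to $+1$ makes the boxes independent. By Proposition~\ref{prop:corr},
\[
  \av{\sigma_0\sigma_x}_{\T_L,\beta,0}\le\big(\av{\sigma_0}^+_{\Lambda_\ell,\beta,0}\big)^2.
\]
At most $(4\ell+3)^3$ vertices $x$ are closer to $0$. Hence $\limsup_LR_L(\beta)\le(\av{\sigma_0}^+_{\Lambda_\ell,\beta,0})^2$, and the claim follows as $\ell\to\infty$. \qed

\subsection{Proof of Proposition~\ref{prop:ES}}\label{app:ES}
Write $x:=e^{2\beta}-1=p/(1-p)$.

(1) The spin marginal is $\mu_{G,\beta,h}$ because $1+(e^{2J}-1)\one[\sigma_u=\sigma_v]=e^{J}e^{J\sigma_u\sigma_v}$ for every $J$. For the edge marginal, fix $\omega\cap E=S$ and sum over $\sigma$ and over the edges at $g$. A component $\mathcal C$ of $(V,S)$ contributes $e^{2h|\mathcal C|}$ if its spin is $+1$, and $1$ otherwise. So $S$ has weight $x^{|S|}e^{2hn}\prod_{\mathcal C}(1+e^{-2h|\mathcal C|})$, which is proportional to $\phi_{G,\beta,h}(S)$.

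(2) Given $\sigma$, an edge $\{u,v\}\in E$ is open with probability $p\,\one[\sigma_u=\sigma_v]=\frac p2(1+\sigma_u\sigma_v)$. We sum this over $E$ and take expectations.

(3) By the same formula, $\E_H[\,|\omega\cap E|\mid\sigma]=\frac p2\big(|E|+\sum_{\{u,v\}\in E}\sigma_u\sigma_v\big)$. The covariance of $\sum_{\{u,v\}\in E}\sigma_u\sigma_v$ with $A$ is $\partial_\beta\av{A}_{G,\beta,h}$.

(4) The law of $\omega$ is the random cluster measure with cluster weight $2$ on $G$ together with the edges at $g$. Such measures are stochastically increasing in each edge parameter~\cite[Chapter 3]{Gri06}. Lowering the parameters of the edges at $g$ to zero and restricting to $E$ gives $\phi_{G,\beta,0}$. \qed

\end{document}
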